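\documentclass{amsart}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\uK}{\underline{K}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pext}{Pext}

\begin{document}
\title{Smale space C$^*$-dynamics are classified by $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to cocycle conjugacy, the automorphisms that mixing Smale spaces induce on their stable and unstable $C^*$-algebras. A complete invariant is the total $K$-theory of the stable algebra together with its automorphism. The same invariant classifies the Ruelle algebras with their gauge actions and determines the homoclinic system. This extends a theorem of Krieger, Bratteli and Kishimoto from shifts of finite type to all mixing Smale spaces. On the way we classify the trace-scaling automorphisms of all stable classifiable $C^*$-algebras that have a unique trace and a nonzero projection.
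\end{abstract}
\maketitle

\section{Introduction}

How much of a hyperbolic dynamical system can be recovered from its $C^*$-algebras? A mixing Smale space $(X,\varphi)$ has a stable algebra $S$, an unstable algebra $U$ and a homoclinic algebra $H$ \cite{Put,PS}. Deeley and Strung \cite{DS} proved that they have finite nuclear dimension. Deeley, Goffeng and Yashinski \cite{DGY} proved that $S$ and $U$ contain nonzero projections and that all three have real rank zero. The algebras are therefore determined by their Elliott invariants. However, the algebras alone do not even remember the entropy, since the full shifts on two and on four symbols have the same $S$, $U$ and $H$. The dynamics is carried by the automorphism $\alpha$ that $\varphi$ induces on each of them, and the real problem is to classify the algebras together with $\alpha$.

For mixing shifts of finite type this was done by Krieger \cite{Kri} and Bratteli and Kishimoto \cite{BK}. Two such shifts have cocycle conjugate stable systems exactly when their matrices are shift equivalent. The proof relies on $S$ being an AF algebra. For a general Smale space, $K_1(S)$ is nonzero and there may be torsion. Automorphisms of such algebras have secondary invariants that cannot be seen on the $K$-groups, namely an extension class and a real valued rotation map \cite{KK}.

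Our main result, Theorem \ref{main}, solves the problem for all mixing Smale spaces. For two such spaces the following are equivalent:
\begin{enumerate}
\item their stable algebras have isomorphic total $K$-theory, compatibly with $\alpha$;
\item their stable systems $(S,\alpha)$ are cocycle conjugate;
\item their unstable systems $(U,\alpha)$ are cocycle conjugate;
\item their Ruelle algebras $S\rtimes\Z$ are isomorphic, compatibly with the gauge actions.
\end{enumerate}
In that case the homoclinic systems $(H,\alpha)$ are cocycle conjugate as well. So one algebraic invariant of $S$ determines all of these $C^*$-dynamical systems. When $K_*(S)$ is torsion free, the invariant is the shift equivalence class of a pair of integer matrices (Corollary \ref{torsionfree}).

The theorem rests on a result that does not mention Smale spaces. Connes \cite{Con} showed that a trace-scaling automorphism of the hyperfinite II$_\infty$ factor is determined by its scaling constant. Versions for stable AF algebras were proved in \cite{EEK,EK,BK}. We obtain the analogue for every stable classifiable $C^*$-algebra with a unique trace and a nonzero projection, with no restriction on the $K$-groups (Theorems \ref{intertwine} and \ref{kkclass}). The closest results beyond the AF case that we know of are those of Matui \cite{Mat} and Lin \cite{LinKis}. They concern unital algebras, where the trace cannot be scaled, and either assume the Rokhlin property or derive it when a power of the automorphism acts trivially on $K$-theory. In our setting no nonzero power does.

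The proof has three ingredients. The first is the Rokhlin property. Kishimoto's method \cite{Kis1,Kis2} needs central projections that are equivalent to their own images under $\alpha$, and these are hard to find when $\alpha$ acts nontrivially on $K$-theory. We obtain them from the fact that the identity map approximately contains every power of $\alpha$ that shrinks the trace. The second ingredient is the intertwining argument of Evans and Kishimoto \cite{EK}, in the form used in \cite{Nak,Mat}, combined with the classification of automorphisms up to asymptotic unitary equivalence \cite{Lin09,LN}. The third removes the secondary invariants. We use an isometry of Kaminker, Putnam and Whittaker \cite{KPW}, together with the projections and unique traces of \cite{DGY}, to show that $\alpha$ acts on $K_*(S)$ like a primitive matrix. This gives a spectral gap, which makes the rotation map irrelevant. It also gives a stationarity property, which reduces $KK$-theory to total $K$-theory.

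The paper is organized as follows. Section \ref{prelim} collects the results we use. Section \ref{rokhlin} constructs Rokhlin towers, and Section \ref{scaling} classifies trace-scaling automorphisms. Section \ref{ktheory} studies the $K$-theory of the stable algebra. The main theorem and some examples are in Section \ref{final}. We write $\K$ for the compact operators and use the same letter for a $*$-homomorphism and the maps it induces on $K$-theory. Kasparov products are written as compositions.

\section{Preliminaries}\label{prelim}

\subsection{Automorphisms and total $K$-theory}

Let $\alpha$ and $\beta$ be automorphisms of separable $C^*$-algebras $A$ and $A'$. A \emph{cocycle conjugacy} from $\alpha$ to $\beta$ is an isomorphism $\theta:A\to A'$ such that $\theta\alpha\theta^{-1}=\Ad w\circ\beta$ for some unitary $w$ in the multiplier algebra $M(A')$. When $A=A'$, we call $\alpha$ and $\beta$ \emph{asymptotically unitarily equivalent} if $\Ad u_t\circ\alpha\to\beta$ pointwise for some norm continuous path of unitaries $(u_t)_{t\ge0}$ in $M(A)$.

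Put $C_0=\C$. For $m\ge2$ let $C_m$ be a separable commutative $C^*$-algebra with $K_0(C_m)=\Z/m$ and $K_1(C_m)=0$. The \emph{total $K$-theory} of $A$ is $\uK(A)=\bigoplus_mK_*(C_m\otimes A)$. Its morphisms preserve the grading and the Bockstein operations. If $A$ satisfies the UCT, then by \cite{DL} there is a natural exact sequence
\begin{equation}\label{umct}
0\to\Pext(K_*(A),K_{*+1}(A'))\to KK(A,A')\to\Hom(\uK(A),\uK(A'))\to0 .
\end{equation}

\subsection{Results from classification}

\begin{define}
A $C^*$-algebra $A$ is \emph{admissible} if it is separable, simple, nuclear, stable and $\mathcal Z$-stable, satisfies the UCT, contains a nonzero projection, and has up to scaling a unique nonzero densely defined lower semicontinuous trace $\tau$. An automorphism $\alpha$ of $A$ is \emph{trace-scaling} if $\tau\circ\alpha=\lambda\tau$ with $\lambda\neq1$.
\end{define}

Let $A$ be admissible. Projections in $A$ satisfy cancellation, and every class $x\in K_0(A)$ with $\tau(x)>0$ is the class of a projection \cite{Ror}. Fix a nonzero projection $e$, normalize $\tau(e)=1$ and put $B=eAe$. We identify $A$ with $B\otimes\K$, with matrix units $e_{ij}$ and $e=e_{11}$.

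Suppose $A$ has a trace-scaling automorphism. Then $\tau(K_0(A))$ is dense in $\R$, so $B$ has real rank zero by \cite[Corollary 7.3]{Ror}, as in \cite{DGY}. By classification \cite{TWW,EG}, $B$ is then an AH algebra with slow dimension growth, and it has tracial rank zero. In particular $A$ is an inductive limit of nuclear UCT algebras with finitely generated $K$-theory.

Let $\gamma\in\Aut(A)$, and let $w_0\in A$ satisfy $w_0^*w_0=\gamma(e)$ and $w_0w_0^*=r\le e$. Put $\rho=\Ad w_0\circ\gamma|_B$. The series $w=\sum_ie_{i1}w_0\gamma(e_{1i})$ converges strictly in $M(A)$, and
\begin{equation}\label{corner}
w^*w=1,\qquad ww^*=r\otimes1,\qquad \Ad w\circ\gamma=\rho\otimes\id_\K .
\end{equation}

We recall the rotation map for $D=A$ or $D=B$. Let $\Aut_0(D)$ be the group of automorphisms with trivial $KK$-class. The mapping torus $M_\gamma$ of $\gamma\in\Aut_0(D)$ gives a split extension
\[0\to K_0(D)\to K_1(M_\gamma)\to K_1(D)\to0 .\]
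A class in $K_1(M_\gamma)$ is represented by a piecewise smooth path of unitaries with $u(1)=\gamma(u(0))$ and $u(t)-1$ integrable for $\tau$. The number $\frac1{2\pi i}\int_0^1\tau(u'(t)u(t)^*)\,dt$ depends only on the class. Composing with a splitting gives an element
\[R(\gamma)\in\Hom(K_1(D),\R)\big/\,\tau\circ\Hom(K_1(D),K_0(D)),\]
which does not depend on the splitting. It is clear from the definition that if $\tau\circ\alpha=\lambda\tau$, then
\begin{equation}\label{rotconj}
R(\alpha\gamma\alpha^{-1})=\lambda\,R(\gamma)\circ\alpha^{-1}.
\end{equation}

\begin{theorem}\label{unital}
Let $B$ and $B'$ be unital simple infinite-dimensional AH algebras with slow dimension growth, real rank zero and unique tracial states.
\begin{enumerate}
\item \textup{\cite{LN}} Suppose $\kappa\in KK(B,B')$ preserves the class of the unit and sends nonzero positive elements of $K_0$ to nonzero positive elements. Then $\kappa$ is the class of a unital embedding, and of an isomorphism if $\kappa$ is invertible.
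\item \textup{\cite{Lin07}} Unital embeddings $B\to B'$ with the same $KK$-class are approximately unitarily equivalent.
\item \textup{\cite{KK,Lin09,LN}} The map $R$ on $\Aut_0(B)$ is a surjective homomorphism. Its kernel consists of the asymptotically inner automorphisms.
\item \textup{\cite[Lemma 3.10]{Mat}} There is a constant $C$ with the following property. Let $u_n:[0,1]\to B$ be paths of unitaries with $\sup_t\|[u_n(t),b]\|\to0$ for all $b\in B$. Then, for large $n$, there are $C$-Lipschitz paths of unitaries with the same endpoints that satisfy the same condition.
\end{enumerate}
\end{theorem}

\begin{cor}\label{stableform}
Let $A$ and $A'$ be admissible algebras that have trace-scaling automorphisms.
\begin{enumerate}
\item If $\kappa\in KK(A,A')$ is invertible and $\tau'\circ\kappa$ is a positive multiple of $\tau$ on $K_0(A)$, then $\kappa$ is the class of an isomorphism.
\item The homomorphism $R$ on $\Aut_0(A)$ is surjective, and every automorphism in its kernel is asymptotically unitarily equivalent to the identity.
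\end{enumerate}
\end{cor}

\begin{proof}
For (1), choose a projection $e'$ with $[e']=\kappa[e]$. Apply Theorem \ref{unital}(1) to $eAe$ and $e'A'e'$, and stabilize. For (2), apply \eqref{corner} with $r=e$. It shows that every $\gamma\in\Aut_0(A)$ is an inner perturbation of $\rho\otimes\id_\K$ for some $\rho\in\Aut_0(B)$. Inner automorphisms have trivial rotation because the unitary group of $M(A)$ is connected. So $R(\gamma)=R(\rho)$, and Theorem \ref{unital}(3) applies.
\end{proof}

\subsection{Central sequences}

Let $A$ be admissible, let $\alpha\in\Aut(A)$, and fix a free ultrafilter $\omega$. Consider the bounded sequences $(x_n)$ in $M(A)$ with $\lim_\omega\|[x_n,a]\|=0$ for all $a\in A$. Let $F$ be their quotient by the sequences with $\lim_\omega\|x_na\|=0$ for all $a\in A$. Then $\alpha$ acts on $F$. The map $(x_n)\mapsto(ex_ne)$ identifies $F$ with $B_\omega\cap B'$, and its inverse is $(y_n)\mapsto(y_n\otimes1)$ \cite{Kir}. We use the following facts.

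\begin{enumerate}
\item[(F1)] The algebra $F$ has a unique tracial state $\tau(x)=\lim_\omega\tau(ex_ne)$, and it has strict comparison of positive elements; see \cite{MS} and \cite[Theorem 4.1]{BBSTWW}. Thus, if $g\in M_m(F)$ is a projection, $h\in F$ is a positive contraction and $(\mathrm{Tr}\otimes\tau)(g)<\tau(h)$, then $g$ is equivalent to a projection in $\overline{hFh}$.
\item[(F2)] Let $J=\{x\in F:\tau(x^*x)=0\}$. Then $F/J$ is the central sequence algebra $N_\omega$ of the hyperfinite II$_\infty$ factor $N=\pi_\tau(A)''$ \cite[Theorem 3.3]{KR}.
\item[(F3)] Consider countably many norm and trace conditions on contractions in $F$ and their images under powers of $\alpha$. If every finite set of them can be met up to any error, then all can be met exactly. This is Kirchberg's $\varepsilon$-test \cite{Kir}. By reindexing, a solution of conditions that involve no given elements of $F$ can be chosen to commute with any given separable subset of $F$.
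\item[(F4)] If $D\subseteq F$ is a separable $\alpha$-invariant $C^*$-subalgebra, there is an $\alpha$-invariant positive contraction $z\in J\cap D'$ that acts as a unit on $D\cap J$. To see this, apply (F3) to Ces\`aro averages of a quasicentral approximate unit of $D\cap J$.
\end{enumerate}

\subsection{Smale spaces and their $C^*$-algebras}\label{smale}

We follow the conventions of \cite{PutHom,DGY}. Smale spaces are assumed infinite and mixing, and $\log\lambda>0$ denotes the entropy. The bracket $[x,y]$ lies in the local stable set of $x$ and the local unstable set of $y$.

Choose disjoint finite invariant sets $P,Q\subseteq X$. The algebra $S$ is the $C^*$-algebra of stable equivalence on $X^u(P)$, and $U$ is that of unstable equivalence on $X^s(Q)$. The algebra $H$ is that of homoclinic equivalence on $X$. On each of them, $\alpha(a)(x,y)=a(\varphi^{-1}x,\varphi^{-1}y)$. Other choices of $P$ and $Q$ give equivariantly Morita equivalent systems, and hence the same total $K$-theory with the same action. Replacing $\varphi$ by $\varphi^{-1}$ turns $(U,\alpha^{-1})$ into the stable system.

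The algebras $S$, $U$ and $S\otimes U$ are admissible. This combines \cite{PS,DS,DY} with the existence of projections and the uniqueness of traces proved in \cite{DGY}. The traces satisfy $\tau_S\circ\alpha=\lambda\tau_S$ and $\tau_U\circ\alpha=\lambda^{-1}\tau_U$.

Both $S$ and $U$ act on $\mathcal H=\ell^2(X^u(P)\cap X^s(Q))$, and $\varphi$ gives a unitary that implements $\alpha$ on both. By \cite[Section 6]{KPW},
\begin{equation}\label{asymp}
ab\in\K(\mathcal H)\quad\text{and}\quad\lim_{n\to+\infty}\|[\alpha^n(a),b]\|=0\qquad(a\in S,\ b\in U).
\end{equation}

Following \cite[Section 5]{KPW}, choose distinct points $g_1,\dots,g_l\in X^u(P)\cap X^s(Q)$. Choose nonnegative $f_k\in C(X)$ with $\sum_k f_k^2=1$, each supported in a sufficiently small ball around $g_k$. Define
\begin{equation}\label{isometry}
V:\mathcal H\to\mathcal H\otimes\mathcal H,\qquad V\delta_y=\sum_kf_k(y)\,\delta_{[y,g_k]}\otimes\delta_{[g_k,y]}.
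\end{equation}
The pair $([y,g_k],[g_k,y])$ determines $y$ and $k$, so $V$ is an isometry. The projection $p=VV^*$ belongs to $S\otimes U$. It corresponds to $1\in H$ under Putnam's Morita equivalence \cite[Theorem 3.1]{Put}; see also \cite{DGY}. That equivalence comes from a groupoid equivalence which $\varphi$ preserves. Hence there is $\nu\in S\otimes U$ with $\nu^*\nu=(\alpha\otimes\alpha)(p)$ and $\nu\nu^*=p$ such that
\begin{equation}\label{homoclinic}
(H,\alpha)\cong\big(p(S\otimes U)p,\ \Ad\nu\circ(\alpha\otimes\alpha)\big).
\end{equation}
In particular, $\alpha\otimes\alpha$ fixes the class $[p]$.

\section{Rokhlin towers}\label{rokhlin}

In this section $A$ is admissible and $\tau\circ\alpha=\lambda\tau$ with $\lambda\ne1$. A \emph{cyclic tower of height $n$} for an automorphism of $F$ is a family of orthogonal projections, indexed by $\Z/n$, that the automorphism shifts by one step.

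\begin{lemma}\label{invariantclass}
Let $k\in\Z$ satisfy $\lambda^k<1$. There is a projection $g\in F$ with $\tau(g)=\lambda^k$ that is equivalent to $\alpha(g)$ in $F$.
\end{lemma}

\begin{proof}
The projection $\alpha^k(e)$ is equivalent to a projection $r\le e$. Let $\rho:B\to B$ and $w$ be given by \eqref{corner} for $\gamma=\alpha^k$. The class $1-[\rho]\in KK(B,B)$ multiplies the trace on $K_0(B)$ by $1-\lambda^k>0$ and sends $[e]$ to $[e-r]$. By Theorem \ref{unital}(1) it is the class of a unital embedding $\rho':B\to(e-r)B(e-r)$. By Theorem \ref{unital}(2) there are unitaries $z_n\in B$ with $\Ad z_n\circ(\rho+\rho')\to\id_B$.

The isometries $W_n=(z_n\otimes1)w\in M(A)$ then satisfy
\[\|W_n\alpha^k(a)-aW_n\|\to0\qquad(a\in A).\]
Since $\alpha$ commutes with $\alpha^k$, the isometries $\alpha(W_n)$ satisfy the same relation. It follows that $g=(W_nW_n^*)$ and $v=(\alpha(W_n)W_n^*)$ belong to $F$. We have $v^*v=g$ and $vv^*=\alpha(g)$, and $\tau(g)=\tau(r)=\lambda^k$.
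\end{proof}

\begin{lemma}\label{tower}
For every $n\ge1$ and $\varepsilon\in(0,1)$ there is a projection $f\in F$ such that $f,\alpha(f),\dots,\alpha^{n-1}(f)$ are orthogonal, $f$ is equivalent to $\alpha(f)$, and $\tau(f)>(1-\varepsilon)/n$.
\end{lemma}

\begin{proof}
Every nonzero power of $\alpha$ scales the trace and is therefore outer on $N$. By Connes' results \cite{Con}, outer automorphisms of $N$ are not centrally trivial, and so $N_\omega$ contains a cyclic tower of height $n$ with sum $1$. Using (F2), lift its base to a positive contraction $h_0\in F$. Then $h_0\alpha^j(h_0)\in J$ for $0<j<n$. Take $z$ as in (F4) for the algebra generated by the orbit of $h_0$, and put $h=(1-z)h_0$. Then $\tau(h)=1/n$ and $h\alpha^j(h)=0$ for $0<j<n$.

Choose $k$ and $m$ with $\lambda^k<1$ and $(1-\varepsilon)/n<m\lambda^k<1/n$, and let $g$ be given by Lemma \ref{invariantclass}. By (F1), the direct sum of $m$ copies of $g$ is equivalent to a projection $f\in\overline{hFh}$. This projection has the required properties.
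\end{proof}

The next two proofs adapt Kishimoto's arguments \cite{Kis1,Kis2}.

\begin{lemma}\label{cyclic}
For every $L\ge1$ there is a cyclic tower of height $L$ for $\alpha$ whose sum has trace $1$.
\end{lemma}

\begin{proof}
Let $M$ be large and let $L'$ be a multiple of $L$ that is much larger than $M$. Take $f$ from Lemma \ref{tower} with $n=L'+M+1$, and take $v\in F$ with $v^*v=f$ and $vv^*=\alpha(f)$. Put $x_0=f$ and $x_j=\alpha^{j-1}(v)\cdots\alpha(v)v$. Then
\[x_j^*x_j=f,\qquad x_jx_j^*=\alpha^j(f),\qquad\alpha(x_j)=x_{j+1}v^* .\]
Let $c_j=\sin(\pi j/2M)$ for $0\le j\le M$, let $c_j=1$ for $M\le j\le L'$, and let $c_j=\cos(\pi(j-L')/2M)$ for $L'\le j\le L'+M$. For $s\in\Z/L'$ put
\[y_s=\sum_{j\equiv s\bmod L'}c_jx_j .\]
These elements have orthogonal ranges and $y_s^*y_s=f$. Since $|c_{j+1}-c_j|\le\pi/2M$, we have $\|\alpha(y_s)v-y_{s+1}\|\le3/M$. Both $\alpha(y_s)v$ and $y_{s+1}$ have range under the sum of the $\alpha^j(f)$ with $0\le j<n$ and $j\equiv s+1$. These sums are orthogonal for distinct $s$. Hence the projections
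\[e_i=\sum_{s\equiv i\bmod L}y_sy_s^*\qquad(i\in\Z/L)\]
satisfy $\|\alpha(e_i)-e_{i+1}\|\le6/M$. Their sum has trace $L'\tau(f)$, which can be made arbitrarily close to $1$. Now apply (F3).
\end{proof}

\begin{prop}\label{twotowers}
For every $n\ge1$ there are a unitary $z\in F$ with $\|z-1\|\le2\pi/n$ and two cyclic towers for $\Ad z\circ\alpha$, of heights $n$ and $n+1$, whose total sum is $1$. All of these can be chosen to commute with a given separable subset of $F$.
\end{prop}

\begin{proof}
Take a tower $(e_i)$ of height $Mn$ from Lemma \ref{cyclic}. The projection $d=1-\sum_ie_i$ is invariant and has trace $0$. By (F1) there is $s\in F$ with $s^*s=d$ and $ss^*\le e_0$. Put
\[t=M^{-1/2}\sum_{k=0}^{M-1}\alpha^{kn}(s),\qquad E_j=\sum_{k=0}^{M-1}e_{j+kn}.\]
Then $(E_j)$ is a cyclic tower of height $n$ with complement $d$. Moreover $t^*t=d$, $tt^*\le E_0$ and $\|\alpha^n(t)-t\|\le2/\sqrt M$. As $M$ is arbitrary, (F3) gives elements with the same properties and with $\alpha^n(t)=t$.

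If $d=0$, take $z=1$ and let the second tower be zero. Otherwise put $t_j=\alpha^j(t)$ for $j\in\Z/n$, and $t_\infty=d$. The products $t_it_j^*$ are matrix units for a copy $D$ of $M_{n+1}(\C)$. On $D$ we have $\alpha=\Ad W$, where $W$ is the direct sum of a cyclic permutation matrix of size $n$ and the matrix $(1)$. The eigenvalues of $W$ are $e^{2\pi ij/n}$ for $0\le j\le n$. Replacing them by $e^{2\pi ij/(n+1)}$ gives a unitary $W'\in D$ with $\|W'-W\|\le2\pi/n$, and $W'$ is conjugate in $D$ to a cyclic permutation matrix of size $n+1$.

Put $z=W'W^*+1-1_D$. Then $\Ad z\circ\alpha$ has a cyclic tower of height $n+1$ with sum $1_D$. The projections $E_j-t_jt_j^*$ form a cyclic tower of height $n$ with sum $1-1_D$. The last assertion follows from (F3).
\end{proof}

\section{Trace-scaling automorphisms}\label{scaling}

\begin{lemma}\label{stability}
Let $\alpha$ be a trace-scaling automorphism of an admissible algebra $A$. For every finite set $\mathcal F\subseteq A$ and $\varepsilon>0$ there are a finite set $\mathcal G\subseteq A$ and $\delta>0$ with the following property. Let $(u_t)_{0\le t\le T}$ be a norm continuous path of unitaries in $M(A)$ with $u_0=1$ and $\|[u_t,a]\|<\delta$ for all $t$ and all $a\in\mathcal G$. Then $u_T=xv\alpha(v)^*$ for unitaries $x,v\in M(A)$ such that
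\[\|[v,a]\|,\ \|(x-1)a\|,\ \|a(x-1)\|<\varepsilon\qquad(a\in\mathcal F).\]
\end{lemma}

\begin{proof}
If not, there is a sequence of paths that is asymptotically central, uniformly in $t$, and for which the conclusion fails at every index. The endpoints define a unitary $w\in F$. It suffices to write $w=v\alpha(v)^*$ with $v\in F$ unitary, because $v$ lifts to a sequence of unitaries in $B\otimes1$. By (F3) it suffices to do so approximately.

Put $w_0=1$ and $w_{j+1}=w\alpha(w_j)$. For each $j$, the paths $u_t\alpha(u_t)\cdots\alpha^{j-1}(u_t)$ are again uniformly asymptotically central. Compress them by $e$, take unitary parts, and apply Theorem \ref{unital}(4). This gives a $C$-Lipschitz path of unitaries $\xi_j:[0,1]\to F$ with $\xi_j(0)=w_j$ and $\xi_j(1)=1$.

Fix $n$. Take $z$ and towers $(e_{m,j})_{j\in\Z/m}$, for $m=n$ and $m=n+1$, as in Proposition \ref{twotowers}. Choose them to commute with the orbits under $\alpha$ of $w$, $\xi_n$ and $\xi_{n+1}$. As in \cite{HO}, define the unitary
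\[v=\sum_{m=n}^{n+1}\sum_{j=0}^{m-1}w_j\,\alpha^j\big(\xi_m(j/m)\big)\,e_{m,j}.\]
The coefficient of $e_{m,j+1}$ in $wz\alpha(v)z^*$ is $w_{j+1}\alpha^{j+1}(\xi_m(j/m))$. For $j+1<m$ it is within $C/m$ of the corresponding coefficient of $v$. For $j+1=m$ it is within $C/m$ of $w_m$, which is the coefficient of $e_{m,0}$ in $v$. Therefore $\|w\alpha(v)-v\|\le(C+4\pi)/n$, and $n$ was arbitrary.
\end{proof}

\begin{theorem}\label{intertwine}
Let $\alpha$ and $\beta$ be trace-scaling automorphisms of an admissible algebra $A$. If they are asymptotically unitarily equivalent, then there is an approximately inner cocycle conjugacy from $\alpha$ to $\beta$.
\end{theorem}

\begin{proof}
After an inner perturbation of $\alpha$, we may assume that the path implementing the equivalence starts at $1$. Let $a_1,a_2,\dots$ be dense in $A$. Put $\gamma_0=\alpha$ and $\gamma_1=\beta$. We construct automorphisms
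\[\gamma_n=\Ad y_n\circ\theta_n\gamma_{\bar n}\theta_n^{-1},\]
where $\bar n\in\{0,1\}$ is the parity of $n$, $y_n$ is a unitary and $\theta_n$ is inner. We start with $y_0=y_1=1$ and $\theta_0=\theta_1=\id$. Once $\gamma_n$ is defined, let $(\mathcal G_n,\delta_n)$ be given by Lemma \ref{stability} for $\gamma_n$, $\varepsilon=2^{-n}$ and
\[\mathcal F_n=\{a_i,\ \theta_n(a_i),\ y_na_i,\ a_iy_n:1\le i\le n\}.\]
Since $\mathcal F_0$ is empty, we can take $\mathcal G_0$ to be empty.

Suppose $\gamma_n$ and $\gamma_{n+1}$ have been defined. Suppose also that there is a path $(u_t)_{t\ge0}$ with $u_0=1$ and $\Ad u_t\circ\gamma_n\to\gamma_{n+1}$ that commutes with $\mathcal G_n$ up to $\delta_n$. This holds for $n=0$. Put $\gamma_{n+2}=\Ad u_T\circ\gamma_n$ and $u'_t=u_Tu_{T+t}^*$. Then $u'_0=1$ and $\Ad u'_t\circ\gamma_{n+1}\to\gamma_{n+2}$. If $T$ is large, the whole path $u'$ commutes with $\mathcal G_{n+1}$ up to $\delta_{n+1}$, and
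\begin{equation}\label{close}
\|\gamma_{n+2}(a_i)-\gamma_{n+1}(a_i)\|<2^{-n}\qquad(i\le n).
\end{equation}
Write $u_T=xv\gamma_n(v)^*$ as in Lemma \ref{stability}. Then $\gamma_{n+2}$ has the required form with $\theta_{n+2}=\Ad v\circ\theta_n$ and $y_{n+2}=xvy_nv^*$. This completes the induction.

By the choice of $\mathcal F_n$, for $i\le n$ each of
\[\theta_{n+2}(a_i)-\theta_n(a_i),\quad\theta_{n+2}^{-1}(a_i)-\theta_n^{-1}(a_i),\quad(y_{n+2}-y_n)a_i,\quad a_i(y_{n+2}-y_n)\]
has norm at most $3\cdot2^{-n}$. So, along even $n$, the $\theta_n$ converge to an approximately inner automorphism $\theta$, and the $y_n$ converge strictly to a unitary $y$. Along odd $n$ we get limits $\theta'$ and $y'$ in the same way. By \eqref{close},
\[\Ad y\circ\theta\alpha\theta^{-1}=\Ad y'\circ\theta'\beta\theta'^{-1}.\]
Hence $\theta'^{-1}\theta$ is the required cocycle conjugacy.
\end{proof}

Thus the cocycle conjugacy classes of trace-scaling automorphisms of $A$ are exactly their conjugacy classes in the quotient of $\Aut(A)$ by the asymptotically inner automorphisms. This quotient is described by $KK$-classes and rotation maps. The rotation map can usually be removed by a conjugation, as we now show.

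\begin{theorem}\label{kkclass}
Let $\alpha$ and $\beta$ be automorphisms of admissible algebras $A$ and $A'$ that scale the traces by $\lambda\ne1$. Suppose $\lambda$ is not an eigenvalue of $\alpha$ on $K_1(A)\otimes\R$. Let $\kappa\in KK(A,A')$ be invertible, with $\kappa[\alpha]=[\beta]\kappa$ and with $\tau'\circ\kappa$ a positive multiple of $\tau$. Then there is a cocycle conjugacy from $\alpha$ to $\beta$ that induces the same map as $\kappa$ on total $K$-theory.
\end{theorem}

\begin{proof}
By Corollary \ref{stableform}(1) we may assume that $A'=A$ and $\kappa=1$. Then $\gamma=\beta\alpha^{-1}$ lies in $\Aut_0(A)$. For $\sigma\in\Aut_0(A)$ we have
\[\sigma\beta\sigma^{-1}\alpha^{-1}=\sigma\gamma(\alpha\sigma\alpha^{-1})^{-1}.\]
By \eqref{rotconj}, the rotation of this automorphism is $R(\gamma)+R(\sigma)\circ(1-\lambda\alpha^{-1})$.

The operator $1-\lambda\alpha^{-1}$ is injective on $K_1(A)\otimes\R$, so its transpose on $\Hom(K_1(A),\R)$ is surjective. By Corollary \ref{stableform}(2) we can therefore choose $\sigma$ so that the rotation vanishes. Then $\sigma\beta\sigma^{-1}$ is asymptotically unitarily equivalent to $\alpha$, and Theorem \ref{intertwine} applies. Both $\sigma$ and approximately inner automorphisms act trivially on total $K$-theory.
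\end{proof}

\section{The $K$-theory of the stable algebra}\label{ktheory}

We return to the notation of Subsection \ref{smale}. By \eqref{asymp}, the formula $a\otimes b\mapsto(\alpha^n(a)b)_n$ defines a $*$-homomorphism $S\otimes U\to\prod_n\K/\bigoplus_n\K$. Lift it to completely positive contractions $\mu_n:S\otimes U\to\K$.

For a separable $C^*$-algebra $D$, the maps $\id_D\otimes\mu_n$ are asymptotically multiplicative. So each $z\in K_*(D\otimes S\otimes U)$ has images $\mu_n(z)\in K_*(D)$, defined for large $n$. Identities involving these classes are always understood to hold for all sufficiently large $n$, depending on the classes involved. The construction is additive, natural in $D$ and compatible with external products. It sends classes of projections to classes of projections. Since $\alpha$ is implemented on $\mathcal H$ by a single unitary,
\begin{equation}\label{shift}
\mu_n((\alpha\otimes1)z)=\mu_{n+1}(z),\qquad\mu_n((1\otimes\alpha)z)=\mu_{n-1}(z).
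\end{equation}

The estimate in the next proof is the one behind the duality theorem for Ruelle algebras in \cite{KPW}. We apply it to $S$ and $U$ themselves.

\begin{lemma}\label{zigzag}
For $x\in K_*(D\otimes S)$ and $y\in K_*(D\otimes U)$ we have
\[\mu_n([p]\times x)=\alpha^n(x),\qquad\mu_n([p]\times y)=\alpha^{-n}(y).\]
In the first formula $\mu_n$ is applied to the factor $S$ of $x$ and the factor $U$ of $p$. In the second it is applied to the factor $S$ of $p$ and the factor $U$ of $y$.
\end{lemma}

\begin{proof}
Write $V\xi=\sum_zV_z\xi\otimes\delta_z$. By \eqref{isometry}, $V_z$ is a finite sum of operators $\delta_y\mapsto f_k(y)\delta_{[y,g_k]}$, each supported on the local unstable set where $[g_k,y]=z$. These belong to $S$. If $a\in S$ is compactly supported, then $V_za=0$ for all but finitely many $z$. So $V$ is an adjointable isometry from the Hilbert module $S$ to $S\otimes\mathcal H$. Hence $a\mapsto VaV^*$ is a $*$-homomorphism $S\to S\otimes\K$ that induces the identity on $K_*(D\otimes S)$.

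We claim that
\begin{equation}\label{intertw}
\|V\alpha^n(a)-(1\otimes\alpha^n(a))V\|\to0\qquad(a\in S).
\end{equation}
It suffices to treat $a\delta_y=c(y)\delta_{h(y)}$, where $h$ is a local stable holonomy in $X^u(P)$ and $c$ is continuous with compact support in the domain of $h$. Put $h_n=\varphi^nh\varphi^{-n}$, $c_n=c\circ\varphi^{-n}$ and $y_k=[g_k,y]$. For large $n$, the map $h_n$ moves points a uniformly small distance within their local stable sets. Therefore $[h_n(y),g_k]=[y,g_k]$, and
\begin{align*}
V\alpha^n(a)\delta_y&=\sum_kf_k(h_n(y))\,c_n(y)\,\delta_{[y,g_k]}\otimes\delta_{[g_k,h_n(y)]},\\
(1\otimes\alpha^n(a))V\delta_y&=\sum_kf_k(y)\,c_n(y_k)\,\delta_{[y,g_k]}\otimes\delta_{h_n(y_k)}.
\end{align*}
The points $\varphi^{-n}(y)$ and $\varphi^{-n}(y_k)$ are exponentially close and lie in one local unstable set. So, for large $n$, if either lies in the support of $c$, then both lie in the domain of $h$ and $h_n(y_k)=[g_k,h_n(y)]$. The two coefficients differ by an amount that tends to $0$ uniformly in $y$. For each $k$, distinct points $y$ give distinct basis vectors. This proves \eqref{intertw}.

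The class $\mu_n([p]\times x)$ is the image of $x$ under the asymptotically multiplicative maps $a\mapsto(1\otimes\alpha^n(a))p$. Since $p=VV^*$, these maps are asymptotic to $a\mapsto V\alpha^n(a)V^*$ by \eqref{intertw}. This gives the first formula. The second is the first formula for $\varphi^{-1}$, because $\alpha^{-n}(b)a$ and $b\,\alpha^n(a)$ are unitarily conjugate.
\end{proof}

Proietti and Yamashita \cite{PY} proved that $K_*(S)$ has finite rank. We need the following more precise information.

\begin{prop}\label{perron}
\leavevmode
\begin{enumerate}
\item There is a finitely generated graded subgroup $\Gamma\subseteq K_*(S)$ with $\alpha(\Gamma)\subseteq\Gamma$ and $K_*(S)=\bigcup_{n\ge0}\alpha^{-n}(\Gamma)$.
\item There is $\xi\in K_0(S)\otimes\R$ with $\tau_S(\xi)=1$ such that, in the finite-dimensional space $K_*(S)\otimes\R$,
\[\lim_{n\to\infty}\lambda^{-n}\alpha^n(x)=\begin{cases}\tau_S(x)\,\xi,&x\in K_0(S),\\0,&x\in K_1(S).\end{cases}\]
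\end{enumerate}
\end{prop}

\begin{proof}
(1) The algebra $S$ is an inductive limit of algebras with finitely generated $K$-theory. So $[p]$ comes from $K_0(S'\otimes U)$ for one such algebra $S'$. Let $\Gamma_0$ be the image of $K_*(S')$ in $K_*(S)$. By Lemma \ref{zigzag} and naturality, every $x\in K_*(S)$ satisfies $\alpha^n(x)\in\Gamma_0$ for large $n$. In particular $\alpha^n(\Gamma_0)\subseteq\Gamma_0$ for large $n$. Hence $\Gamma=\sum_{n\ge0}\alpha^n(\Gamma_0)$ is finitely generated and has the stated properties.

(2) By the K\"unneth theorem, $m[p]=\sum_is_i\times u_i$ for some $m\ge1$ and finitely many pairs $s_i\in K_*(S)$, $u_i\in K_*(U)$ of equal degree. Lemma \ref{zigzag} gives
\begin{equation}\label{reproduce}
m\,\alpha^n(x)=\sum_i\pm\,\mu_n(x\times u_i)\,s_i .
\end{equation}
The sum runs over the $i$ for which $u_i$ has the degree of $x$. The signs do not depend on $n$ and are positive in even degree.

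Choose nonzero projections $e\in S$ and $e'\in U$, and normalize the traces so that both have trace $1$. Put $\tau=\tau_S\otimes\tau_U$ and $r_n=\mu_n([e\otimes e'])\ge0$. A class in $K_0(S\otimes U)$ of positive trace is the class of a projection, so $\mu_n$ is eventually nonnegative on it. Hence, for $z\in K_0(S\otimes U)$ and rational numbers $c<\tau(z)<c'$,
\[c\,r_n\le\mu_n(z)\le c'r_n .\]
Since $\alpha^n[e]$ has nonzero trace, \eqref{reproduce} now shows that $r_n\ne0$ for large $n$. It follows that $\mu_n(z)/r_n\to\tau(z)$.

A product of two $K_1$-classes has trace zero, because it is an image of the Bott class of the $2$-torus. So \eqref{reproduce} gives $\alpha^n(x)/r_n\to0$ for $x\in K_1(S)$. For $x\in K_0(S)$ it gives $\alpha^n(x)/r_n\to\tau_S(x)\xi'$, where $\xi'=m^{-1}\sum\tau_U(u_i)s_i$ is summed over the even pairs. We have $\tau_S(\xi')=\tau(p)>0$. Taking $x=[e]$ and applying $\tau_S$, we find $\lambda^n/r_n\to\tau(p)$. The result follows with $\xi=\xi'/\tau(p)$.
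\end{proof}

\section{Classification of Smale space $C^*$-dynamics}\label{final}

Let $(X,\varphi)$ and $(Y,\psi)$ be mixing Smale spaces. Subscripts indicate which space an object belongs to, and all the induced automorphisms are denoted by $\alpha$.

\begin{prop}\label{lift}
Let $\kappa:\uK(S_X)\to\uK(S_Y)$ be an isomorphism that commutes with $\alpha$. Then there is a cocycle conjugacy $S_X\to S_Y$ that induces $\kappa$ or $-\kappa$.
\end{prop}

\begin{proof}
By Proposition \ref{perron}(2), $\lambda$ is the spectral radius of $\alpha$ on $K_0(S)\otimes\R$, so it is the same for $X$ and $Y$. The same proposition shows that $\lambda$ is not an eigenvalue on $K_1(S)\otimes\R$. It also gives $\tau_Y(\kappa x)=\tau_Y(\kappa\xi_X)\,\tau_X(x)$ for $x\in K_0(S_X)$. The constant is nonzero, and after changing the sign of $\kappa$ we may assume that it is positive.

By \eqref{umct}, $\kappa$ lifts to a class $\tilde\kappa\in KK(S_X,S_Y)$, and every lift is invertible by the UCT. Put $G=K_*(S_X)$ and $G'=K_{*+1}(S_Y)$. The difference $\tilde\kappa-[\alpha]\tilde\kappa[\alpha]^{-1}$ lies in $\Pext(G,G')$. If the map $\eta\mapsto\eta-\alpha\eta\alpha^{-1}$ is surjective on $\Pext(G,G')$, we can correct $\tilde\kappa$ so that it commutes with $[\alpha]$. Theorem \ref{kkclass} then finishes the proof.

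To prove surjectivity, put $\Gamma_n=\alpha^{-n}(\Gamma)$ with $\Gamma$ as in Proposition \ref{perron}(1). The standard sequence
\[0\to\bigoplus_{n\ge0}\Gamma_n\to\bigoplus_{n\ge0}\Gamma_n\to G\to0\]
is a pure projective resolution. So $\Pext(G,G')$ is a quotient of $\prod_{n\ge0}\Hom(\Gamma_n,G')$. The automorphism $\alpha^{-1}$ of $G$ lifts to the resolution by mapping $\Gamma_n$ onto $\Gamma_{n+1}$. Hence our map is induced by
\[(f_n)_n\mapsto(f_n-\alpha f_{n+1}\alpha^{-1})_n .\]
This is surjective on the product, because one can put $f_0=0$ and solve for $f_1,f_2,\dots$ in turn.
\end{proof}

\begin{prop}\label{transpose}
Let $\theta:S_X\to S_Y$ be a cocycle conjugacy. Then there is a cocycle conjugacy $\eta:U_Y\to U_X$ such that $(1\otimes\eta)[p_Y]=(\theta\otimes1)[p_X]$ in $K_0(S_Y\otimes U_X)$.
\end{prop}

\begin{proof}
The class $q=(\theta\otimes1)[p_X]$ is fixed by $\alpha\otimes\alpha$. For separable $D$ define
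\[T:K_0(D\otimes U_Y)\to K_0(D\otimes U_X),\qquad T(y)=\alpha^n\mu_n^Y(q\times y).\]
By \eqref{shift} and the invariance of $q$, this does not depend on large $n$, and $T$ commutes with $\alpha$. It is natural in $D$. By the universal property of $KK$ \cite{Hig}, it is then natural for $KK$-classes in the variable $D$. So it restricts to a morphism $\uK(U_Y)\to\uK(U_X)$. Taking $D=S_Y$, Lemma \ref{zigzag} gives
\begin{equation}\label{unit}
T[p_Y]=(\alpha\otimes\alpha)^n(q)=q .
\end{equation}

Define $T'$ in the same way from $q'=(\theta^{-1}\otimes1)[p_Y]$. We show that $T'T=\id$. The maps $\mu_k^X\otimes\mu_n^Y$ are asymptotically multiplicative as $\min(k,n)\to\infty$. Apply them to $q'\times q\times y$, pairing $S_X$ with $U_X$, and pairing $S_Y$ with the factor $U_Y$ of $y$. This gives classes $t_{k,n}\in K_0(D\otimes U_Y)$ for all large $k$ and $n$. By \eqref{shift} and the invariance of $q$ and $q'$,
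\[t_{k,n+1}=t_{k+1,n}=\alpha^{-1}(t_{k,n}).\]
So $\alpha^{k+n}(t_{k,n})$ is constant for large $k$ and $n$. We compute this constant in two ways.

If $k$ is large compared with $n$, we may apply $\mu_n^Y$ first. This gives
\[t_{k,n}=\mu_k^X(q'\times\alpha^{-n}Ty)=\alpha^{-k-n}T'Ty .\]
If $n$ is large compared with $k$, we may apply $\mu_k^X$ first. Lemma \ref{zigzag} gives $\mu_k^X(q'\times q)=(\alpha^k\otimes1)[p_Y]$, and then
\[t_{k,n}=\mu_{n+k}^Y([p_Y]\times y)=\alpha^{-k-n}y .\]
Thus $T'T=\id$, and $TT'=\id$ by symmetry.

Proposition \ref{lift}, applied to $\varphi^{-1}$ and $\psi^{-1}$, now gives a cocycle conjugacy $\eta:U_Y\to U_X$ that induces $\pm T$ on total $K$-theory. A UCT algebra with finitely generated $K$-theory is $KK$-equivalent to a finite direct sum of algebras $C_m$ and their suspensions. Hence $1\otimes\eta=\pm T$ whenever $D$ is an inductive limit of such algebras, and in particular for $D=S_Y$. By \eqref{unit}, $(1\otimes\eta)[p_Y]=\pm q$. Both $(1\otimes\eta)[p_Y]$ and $q$ have positive trace, so the sign is positive.
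\end{proof}

\begin{theorem}\label{main}
For mixing Smale spaces $(X,\varphi)$ and $(Y,\psi)$, the following are equivalent.
\begin{enumerate}
\item There is an isomorphism $\uK(S_X)\to\uK(S_Y)$ that commutes with $\alpha$.
\item The systems $(S_X,\alpha)$ and $(S_Y,\alpha)$ are cocycle conjugate.
\item The systems $(U_X,\alpha)$ and $(U_Y,\alpha)$ are cocycle conjugate.
\item There is an isomorphism $S_X\rtimes\Z\to S_Y\rtimes\Z$ that commutes with the gauge actions of the circle.
\end{enumerate}
If these conditions hold, then $(H_X,\alpha)$ and $(H_Y,\alpha)$ are cocycle conjugate. Moreover, up to sign, every isomorphism as in \textup{(1)} is induced by a cocycle conjugacy.
\end{theorem}

\begin{proof}
Inner automorphisms act trivially on total $K$-theory, so (2) implies (1). The converse and the last assertion are Proposition \ref{lift}. Proposition \ref{transpose} shows that (2) implies (3), and inverting the homeomorphisms gives the converse.

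A cocycle conjugacy extends to an isomorphism as in (4). Conversely, such an isomorphism restricts to an isomorphism of the fixed point algebras $S_X\to S_Y$. It carries the implementing unitary to the product of a unitary in $M(S_Y)$ with the implementing unitary. The restriction is therefore a cocycle conjugacy.

Finally, let $\theta$ and $\eta$ be as in Proposition \ref{transpose}. Put $\Theta=\theta\otimes\eta^{-1}$ and $\gamma=\alpha\otimes\alpha$. Then $\Theta\gamma\Theta^{-1}=\Ad w\circ\gamma$ for a unitary $w$, and $\Theta[p_X]=[p_Y]$. By cancellation there is $s\in S_Y\otimes U_Y$ with $s^*s=\Theta(p_X)$ and $ss^*=p_Y$. Under the identification \eqref{homoclinic}, $\Psi=\Ad s\circ\Theta$ is an isomorphism $H_X\to H_Y$. It satisfies $\Psi\alpha\Psi^{-1}=\Ad u\circ\alpha$, where
\[u=s\,\Theta(\nu_X)\,w\,\gamma(s^*)\,\nu_Y^*\]
is a unitary in $H_Y$.
\end{proof}

In particular, the cocycle conjugacy classes of the stable and unstable systems do not depend on the sets $P$ and $Q$.

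Suppose $K_*(S)$ is torsion free. Then the group $\Gamma$ of Proposition \ref{perron} is free abelian, and $\alpha$ acts on its even and odd parts by integer matrices $M_0$ and $M_1$. The group $K_j(S)$ with its automorphism is the stationary inductive limit defined by $M_j$.

\begin{cor}\label{torsionfree}
If $K_*(S_X)$ and $K_*(S_Y)$ are torsion free, then the conditions of Theorem \ref{main} hold if and only if $M_j(X)$ and $M_j(Y)$ are shift equivalent over $\Z$ for $j=0,1$.
\end{cor}

\begin{proof}
In this case $K_*(C_m\otimes S)=K_*(S)\otimes\Z/m$ naturally, so (1) only concerns $K_0$ and $K_1$. Two stationary limits are isomorphic, together with their automorphisms, exactly when the matrices are shift equivalent \cite[Section 7.5]{LM}.
\end{proof}

\begin{ex}
For a mixing shift of finite type, $K_1(S)=0$ and $K_0(S)$ is Krieger's dimension group. Corollary \ref{torsionfree} then recovers the theorem of \cite{Kri,BK}. Kim and Roush \cite{KimRoush} found shift equivalent mixing shifts that are not conjugate. So the conditions of Theorem \ref{main} do not imply topological conjugacy.
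\end{ex}

\begin{ex}
Consider a primitive aperiodic substitution with matrix $M$. Assume that the images of all letters begin with one common letter and end with one common letter. Its tiling space is a mixing Smale space \cite{AP}. The group $K_0(U)$ is the stationary limit of the transpose of $M$, and $K_1(U)=\Z$ with the trivial action. Hence two such substitutions have cocycle conjugate stable systems exactly when their matrices are shift equivalent. In particular, the order of the letters in the substituted words has no effect on the cocycle conjugacy class of any of the three systems.
\end{ex}

\begin{ex}
Let $\varphi$ be a hyperbolic automorphism of $\mathbb T^d$ with stable subspace $E$. Then $S$ is Morita equivalent to $C(\mathbb T^d)\rtimes E$. Connes' Thom isomorphism identifies $K_*(S)$ with $\bigwedge^*\Z^d$, with the parity shifted by $\dim E$. The automorphism is the one induced by $\varphi^{-1}$ on cohomology, multiplied by the sign of $\det(\varphi|_E)$. So the stable and unstable systems of hyperbolic toral automorphisms are classified by the integral conjugacy classes of two explicit matrices of size $2^{d-1}$.
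\end{ex}

\begin{ex}
The homoclinic system alone is a weaker invariant. For the full shifts on two and on four symbols, it is a shift automorphism of the UHF algebra of type $2^\infty$. These two automorphisms are cocycle conjugate by \cite{Kis1,Kis2}. The stable systems are not, since they scale the trace by $2$ and by $4$.
\end{ex}

\end{document}
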